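\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}

\swapnumbers

\newtheorem{pro}{Proposition}
\newtheorem{thm}[pro]{Theorem}
\newtheorem{clm}[pro]{Claim}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\bdy}{\partial}

\title[Finiteness of topologically minimal surfaces]{On the finiteness of topologically minimal surfaces of bounded index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a closed, orientable, irreducible, non-Haken 3-manifold the disk complex of a Heegaard surface becomes arbitrarily highly connected as the genus grows. Such a manifold therefore has only finitely many Heegaard surfaces of each topological index. The case of index one is Li's finiteness theorem for irreducible Heegaard splittings.
\end{abstract}

\maketitle

Let $S$ be a Heegaard surface in a closed, orientable 3-manifold $M$. The isotopy classes of compressing disks for $S$, on both of its sides, are the vertices of the \textit{disk complex} $\Gamma(S)$. A set of classes spans a simplex when it can be realized by disjoint disks.

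\begin{dfn}
The surface $S$ is \textit{topologically minimal} if $\Gamma(S)$ is not contractible. Its \textit{topological index} is then the least $n$ for which $\pi_{n-1}(\Gamma(S))$ is non-trivial, or 0 when $\Gamma(S)$ is empty.
\end{dfn}

This definition is due to Bachman \cite{Bac10}, who modeled it on the Morse index of a minimal surface. Index 1 means strongly irreducible, and index 2 means critical. Bachman and Johnson \cite{BJ10} showed that every index occurs, using a sequence of toroidal manifolds, and Campisi and Rathbun \cite{CR18} found hyperbolic examples. Less is known inside a single manifold. Lee \cite{Lee15} built topologically minimal surfaces of unbounded genus near any incompressible surface, and Campisi and Torres \cite{CT20} showed that the genus $g$ Heegaard surface of $S^3$ has index $2g-1$. On the geometric side, a generic metric of positive scalar curvature has only finitely many embedded minimal surfaces of each index \cite{CKM17}. We prove a topological counterpart:

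\begin{thm}
\label{t:Finiteness}
Let $M$ be a closed, orientable, irreducible, non-Haken 3-manifold. For each $n$ there is a number $g_n$ such that $\Gamma(S)$ is $(n-1)$-connected for every Heegaard surface $S\subset M$ of genus greater than $g_n$. Up to isotopy, $M$ contains only finitely many Heegaard surfaces of each topological index.
\end{thm}

By \cite{CG87}, irreducible splittings of such a manifold are strongly irreducible. So for $n=1$ this is the theorem of Li \cite{Li06} that $M$ has finitely many irreducible Heegaard splittings, made effective for hyperbolic $M$ by Colding and Gabai \cite{CG18}. We do not assume Li's bound on genus, and thus obtain a new proof of it, which uses no almost normal surfaces. The hypothesis that $M$ is non-Haken cannot be dropped, because of the index 1 examples of Casson and Gordon described in \cite{Li06}. Our proof gives no explicit value for $g_n$.

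In \cite{BJ10} the index is raised by passing to cyclic covers, and the manifold changes each time. Theorem \ref{t:Finiteness} lets us do this within one non-Haken manifold, such as the Brieskorn sphere $\Sigma(2,3,7)$:

\begin{thm}
\label{t:Seifert}
Let $M$ be an orientable Seifert fibered space over $S^2$ with three exceptional fibers and finite first homology. Then $M$ contains Heegaard surfaces of arbitrarily high topological index, each of which is the lift of an index 1 surface under a cyclic covering.
\end{thm}

To prove Theorem \ref{t:Finiteness} we turn a sphere in $\Gamma(S)$ into an $n$-parameter family of copies of $S$, pinched along compressing disks at the boundary, as in \cite{Bac10}. We deform the family until every member is either pinched or has bounded combinatorial area, with a bound independent of $S$. If the genus is large then every member has an evident compression, and these compressions contract the sphere. The deformation rests on the fact that a surface of large area has many pieces trapped in balls with small boundary. Surgery on such a boundary either compresses the surface or removes the piece. To find the balls we pass to a limiting measured lamination, as Li does. The surgeries are performed in families by Hatcher's device of parallel levels \cite{Hat76}, and are combined in the manner of the Almgren--Pitts argument \cite{Pit81}.

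Until the proof of Theorem \ref{t:Finiteness} is complete, we fix $M$ and $n\ge1$, and $S$ has genus $g\ge2$. By \cite{CT20} we may assume $M\ne S^3$, so that $\pi_1(M)$ is non-trivial by the Poincar\'e conjecture. Three standard facts will be used repeatedly. Compressing disks with disjoint boundaries can be made disjoint. If a sphere transverse to $S$ meets it in some loop essential in $S$, then an innermost such loop bounds a compressing disk. Finally, the complement of disjoint disks in $S$ carries $\pi_1(M)$, so it does not lie in a ball.

Fix a smooth simplicial triangulation of $M$, with 1-skeleton $G$. The \textit{weight} of a surface $A$ is $w(A)=|A\cap G|$. Push each triangle slightly to one side, keeping its boundary fixed. This produces copies $X_t$ of the 2-skeleton, for $t\in[0,1]$, which meet only in $G$, and do so like the pages of a book. A \textit{skeleton} is a union $X$ of at most $2^n$ of the $X_t$. It divides $M$ into balls, called \textit{cells}. There are finitely many combinatorial types of skeleta. Let $d$ bound the number of triangles of a skeleton at an edge of $G$.

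Suppose $A$ is a compact surface transverse to $X$, with $\bdy A\cap X=\emptyset$. After we delete its closed curves in the interiors of triangles, $A\cap X$ is a graph $\Theta$ of valence at most $d$. We call the vertices of $\Theta$ \textit{points} and its edges \textit{arcs}. There are $w(A)$ points. If $P$ is a set of points then $\Theta[P]$ consists of $P$ and all arcs with both ends in $P$.

\begin{dfn}
Fix an integer $\beta\ge1$. Let $H$ be a connected subgraph of $\Theta$, with regular neighborhood $R$ in $A$. We call $H$ \textit{light} if it has at most $\beta$ points and $R$ is planar. If $Y$ is a connected graph in the interior of $R$, we call $(H,Y)$ a \textit{marker} when the following holds: whenever $R$ is a subsurface of a closed surface $F$, every disk in $F$ that contains $Y$ contains more than $\beta$ points of $H$.
\end{dfn}

For example, $(H,Y)$ is a marker if $Y$ itself contains more than $\beta$ points. Note that when $u$ points are deleted from a subgraph of $\Theta$, the new light components have at most $d\beta u$ points in all.

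Our measured laminations are those determined by weights on a branched surface; see \cite[Section 3]{Li07}. The measure has full support and no atoms. By \cite[Theorem I.3.2]{MS88}, the lamination is a finite disjoint union of \textit{pieces}, each an exceptional minimal set or an $I$-bundle foliated by compact leaves. Outside a compact set, a completed complementary region is an $I$-bundle. An \textit{end-compression} of the region is a properly embedded half-plane which, outside a compact set, is the union of the fibers over a proper ray. The assumption that $M$ is non-Haken enters only through the following result.

\begin{thm}[\cite{GO89}, \cite{FO84}; see Section 3 of \cite{Li06}]
\label{t:Essential}
Let $\lambda$ be a non-empty measured lamination in a closed, orientable, irreducible 3-manifold. Suppose no leaf is a sphere or a torus bounding a solid torus, and every complementary region is irreducible, has incompressible boundary, and has no end-compression. Then the manifold is Haken.
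\end{thm}

\begin{clm}
\label{c:Lamination}
If $\lambda\subset M$ is a non-empty measured lamination with no sphere leaf, then some complementary region is reducible, has compressible boundary, or has an end-compression.
\end{clm}

\begin{proof}
Take a counterexample with the fewest pieces, among all closed, orientable, irreducible, non-Haken manifolds, including $S^3$. By Theorem \ref{t:Essential}, some leaf bounds a solid torus $T$. After shrinking $T$ across parallel leaves, we may assume that $\bdy T$ lies on a complementary region inside $T$. This region has incompressible boundary, so $\lambda'=\lambda\cap \operatorname{int}T$ is non-empty. It has fewer pieces than $\lambda$.

Embed $T$ in $S^3$ as a neighborhood of a non-trivial knot. The complementary regions of $\lambda'$ in $S^3$ are regions of $\lambda$, except for one, which is a region of $\lambda$ glued to the knot exterior along an incompressible torus. An innermost disk argument on this torus shows that $\lambda'$ is again a counterexample, a contradiction.
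\end{proof}

\begin{clm}
\label{c:Markers}
For each $\eta>0$ there is an integer $b$ with the following property. If $X$ is a skeleton and $A$ is a surface as above, of weight $w\ge b$, then for some $\beta\le b$ there are
\begin{enumerate}
\item at least $w/b$ markers $(H_j,Y_j)$, with disjoint neighborhoods $R_j$, such that each $H_j$ has at most $b$ points,
\item balls $B_j$ with $Y_j\subset \operatorname{int}B_j$, whose boundaries are pairwise disjoint, are transverse to $G$, and have weight at most $2\beta$, and
\item a set $P$ of at least $(1-\eta)w$ points, such that $\Theta[P]$ misses every $\bdy B_j$ and has no light component.
\end{enumerate}
Without changing $\beta$, $P$ or the $H_j$, we may take each $R_j$ to be as close to $H_j$ as we like.
\end{clm}

\begin{proof}
The graph $\Theta$ meets the boundary of each cell in disjoint loops, which we call its \textit{curves}. Capping these with disjoint disks in the cells gives a closed surface that agrees with $A$ near $\Theta$. An isotopy preserving this surface, $G$, and each arc of $\Theta$ shrinks the $R_j$ toward the $H_j$, and carries the balls along. So the last assertion is automatic, and we may assume $A$ is this closed surface.

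If the claim is false then, for a fixed $X$, there is a sequence of surfaces with $w\to\infty$ for which it fails with $b\to\infty$. It suffices to verify the conclusion, with a single $b$, along a subsequence. We pass to subsequences freely, and \textit{many} will mean at least $\delta w$, for some $\delta>0$ that does not depend on the surface.

\smallskip
\noindent\textit{Case 1. For some $k$, the number of sphere components of $A$ of weight $k$ is not $o(w)$.} Take the least such $k$. Then $k\ge2$, and we set $\beta=k-1$. Each of these spheres lies in a ball bounded by a nearby parallel copy, of weight $k\le2\beta$. Let $H_j=Y_j$ be the components of $\Theta$ on these spheres. The light components of $\Theta$ are those on spheres of smaller weight. They contain $o(w)$ points, and we let $P$ consist of all other points.

\smallskip
From now on, for each fixed $\beta$ the light components of $\Theta$ contain $o(w)$ points. It is then enough to find a fixed $\beta$, many disjoint markers of bounded size, and one ball $B$ containing all the $Y_j$ in its interior, such that
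\begin{equation}
\label{e:Ball}
w(\bdy B)\le2\beta,\quad\text{and $\bdy B$ meets at most }\frac{\eta w}{4(1+d\beta)}\text{ arcs of }\Theta.
\end{equation}
Indeed, we may take the $\bdy B_j$ parallel to $\bdy B$, and obtain $P$ by deleting the ends of these arcs and then all light components. Call a curve \textit{normal} if it meets no edge of $G$ twice.

\smallskip
\noindent\textit{Case 2. Many points lie on curves that are not normal.} Let $e$ be the number of edges of $G$. A \textit{return} is a path in a curve whose ends are distinct points on one edge of $G$, and which has no other pair of points on a common edge. It has at most $e+1$ points. Its \textit{base} is the segment of the edge between its ends. Fix a small $\alpha>0$, and call a return \textit{narrow} if its base has at most $\alpha w$ points.

We first find many disjoint narrow returns on the boundary of one cell. A curve with $k$ points that is not normal contains at least $k/(2e+2)$ disjoint returns, so this is clear if all returns are narrow. Otherwise, let $C$ be a cell with a return that is not narrow. Such a return and its base form a simple loop in the sphere $\bdy C$. Among the disks in $\bdy C$ bounded by such loops, let $D$ be minimal under inclusion. Each point in the interior of its base starts a path of $\Theta$ into $D$, which next meets $\bdy D$ on the base. This gives at least $(\alpha w-2)/2$ disjoint paths, each containing a return. Since $D$ meets each edge of $C$ in a connected set, the bases of these returns lie in $D$. By minimality they are narrow.

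Divide the edges of $G$ into a bounded number of blocks, each with at most $\alpha w$ points. Many of our returns have the same number $k$ of points, and visit the same blocks in the same order. Call these $Y_j=H_j$. Their points lie in a union $J$ of $k-1$ segments of $G$, each containing at most $3\alpha w$ points. Let $B$ be a thin regular neighborhood of the cone on $J\cup\bigcup Y_j$ from the center of the cell. Then $w(\bdy B)=2(k-1)$, and the returns are markers for $\beta=k-1\le e$. Every arc that meets $\bdy B$ has an end in $J$, so there are at most $3\alpha edw$ of these. Thus \eqref{e:Ball} holds if $\alpha$ was small enough.

\smallskip
\noindent\textit{Case 3. Only $o(w)$ points lie on curves that are not normal.} There are finitely many types of normal curves in each cell. The number of curves of each type, divided by $w$, converges. The limits are not all zero and satisfy the matching equations, and the types with positive limit can be realized disjointly. They are therefore weights on a branched surface, and determine a measured lamination $\lambda$ made of normal disks.

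Make the arcs of $\lambda$ in each triangle straight. Isotope $A$, preserving the cells, so that its points are evenly spaced with respect to the transverse measure on each edge that meets $\lambda$, and its arcs joining distinct edges are straight. Up to an error of $o(w)$, the $j$th arc from a corner of a triangle joins the $j$th points on the two sides. Hence the counting measure on the straight arcs of $\Theta$, divided by $w$, converges weakly to the transverse measure on the arcs of $\lambda$. The remaining arcs number $o(w)$. We also arrange that $A$ and $\lambda$ are products in a fixed collar of the boundary of each cell.

Let $p$ be a point of $G$ on a leaf $\ell$, and fix $r$ and a small $\epsilon>0$. All but $o(w)$ arcs of $\Theta$ lie only on normal curves and are $\epsilon$-close to arcs of $\lambda$. As the valence is bounded, there are many points $q$ within $\epsilon$ of $p$ for which this is true of every arc in the $r$-neighborhood of $q$ in the graph $\Theta$. An arc of $\lambda$ in a given triangle depends continuously on its initial point. So if $\epsilon$ is small, a path of length at most $r$ from $q$ stays close to the path from $p$ in $\ell$ through the same triangles. The latter paths reach only finitely many points of $G$, so two of them end together whenever the corresponding paths from $q$ do. We obtain a local homeomorphism $\pi$ to $\ell$ from the union of the disks of $A$ whose boundaries lie in this $r$-neighborhood. Any given path from $p$ lifts to a path from $q$ once $r$ is large. If the path lies in the collars then, for small $\epsilon$, the lift is as close to it as we wish.

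In particular a sphere leaf would lift to many spheres of a fixed weight, as in Case 1. So $\lambda$ has no sphere leaf, and Claim \ref{c:Lamination} applies. We use it to find $\beta$, a ball $B$ satisfying \eqref{e:Ball} for large $w$, and an embedded $\gamma\subset\operatorname{int}B$, which is either a path in a leaf through more than $\beta$ points of $G$, or an essential loop in an orientable leaf. An isotopy in the leaf lets us assume that $\gamma$ starts on $G$ and lies in the collars.

If a region is reducible, there is a ball $B$ that contains a leaf and whose boundary misses $\lambda$. Then $\bdy B$ meets $o(w)$ arcs. Choose $\beta\ge w(\bdy B)/2$. A non-compact leaf contains paths through any number of points of $G$, and a compact leaf in $B$ is orientable and contains an essential loop.

If a region has compressible boundary, let $\Delta$ be a compressing disk, let $\gamma=\bdy\Delta$, and let $\beta$ be the number of points of $\Delta\cap G$.

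If a region has an end-compression, we may assume that this half-plane meets $G$ in a finite number $k_0$ of points. Its ray passes through infinitely many of the slabs between parallel normal disks, and $G$ meets each slab in fibers. In $k_0+1$ distant slabs, push the ray aside so as to run through one of these fibers. Then cut off the end of the half-plane to get a compact disk $\Delta$. The set $\Delta\cap G$ has $\beta=2k_0+1$ components, while the path $\gamma=\Delta\cap\lambda$ passes through $2k_0+2$ points of $G$.

In the last two cases $\Delta$ is embedded in $M$, as no leaf is isolated. Let $B$ be a thin regular neighborhood of $\Delta$, so that $w(\bdy B)=2\beta$. The arcs of $\lambda$ that meet $\Delta$ have measure zero. Those that meet $B$ therefore have measure as small as we please, with $\beta$ unchanged, and \eqref{e:Ball} follows from weak convergence.

Now let $p$ be the initial point of $\gamma$, and let $q$ be one of the many points above. If $\gamma$ is a path, let $Y$ be its lift from $q$. If $\gamma$ is a loop, let $Y$ be the image of the lift of $\gamma^\beta$. In both cases $Y\subset\operatorname{int}B$. Let $H_0$ be the union of the boundaries of the normal disks that meet $Y$, and let $H$ be spanned by the points within distance $\beta+1$ of $H_0$. If $Y$ has more than $\beta$ points then $(H,Y)$ is a marker. Otherwise the lift has closed up, and $Y$ is a simple loop which $\pi$ maps to a non-zero power of $\gamma$. This power is non-trivial in $\pi_1(\ell)$, which is torsion free.

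We check that $(H,Y)$ is a marker in this case too. Suppose $R\subset F$, and $Y$ bounds a disk $E\subset F$ with at most $\beta$ points of $H$. Let $R'$ be the component of $R\cap E$ that contains $Y$. View $R$ as a union of disks about the points and bands about the arcs. The disk about a point outside $H_0$ misses $Y$, so it lies in $R'$ or misses $R'$. Since $R'$ is connected and has at most $\beta$ points, it only reaches points within distance $\beta$ of $H_0$. All arcs of $\Theta$ at these points belong to $H$. Thus each component of $\bdy R'$ other than $Y$ is parallel in $R$ to a normal curve, and $\pi$ sends it to a trivial loop. As $R'$ is planar, $\pi(Y)$ is trivial, a contradiction.

The graphs $H$ have bounded size, and each meets a bounded number of the others. So many of them are pairwise disjoint.
\end{proof}

Surgery on a sphere could raise the weight of a surface. We prevent this with an exchange argument of the kind used by Meeks and Yau \cite{MY81}. For a loop $c$ on a sphere, let $m(c)$ be the smaller of the weights of the two disks it bounds there. Surfaces in the next claim are in general position.

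\begin{clm}
\label{c:LeastWeight}
Let $Z\subset M$ be a compact graph, with connected subgraphs $Y_1,\dots,Y_N$. Suppose there are balls $B_j\supset Y_j$ whose boundaries are disjoint spheres in $M\setminus Z$, each of weight at most $2\beta$. Then such balls may be chosen so that, in addition, every disk $E\subset M\setminus Z$ with boundary in $\Sigma=\bigcup\bdy B_j$ satisfies $w(E)\ge m(\bdy E)$.
\end{clm}

\begin{proof}
Among all such systems choose one of least total weight. If the conclusion fails, let $E$ be a counterexample whose interior meets $\Sigma$ in the fewest loops.

Suppose there are no such loops, and $\bdy E\subset\bdy B_j$. Surgery on $\bdy B_j$ along $E$ gives two spheres, both of smaller weight. If $E\subset B_j$ then one of them bounds a ball containing $Y_j$, since $Y_j$ is connected. Otherwise $E$ cuts the exterior of $B_j$ into two parts. These are not both balls, as $M\ne S^3$, so by irreducibility one of the spheres bounds a ball containing $B_j$. Either way the total weight can be reduced.

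So there are such loops. Each of them, $c$, bounds a subdisk $E_c\subset E$, and $w(E_c)\ge m(c)$ by our choice of $E$. It also bounds a disk $D_c\subset\Sigma$ of weight $m(c)$. Choose $c$ and $D_c$ so that $D_c$ is minimal under inclusion. The interior of $D_c$ then misses the interior of $E$. If it contained $\bdy E$ we would have $m(\bdy E)\le m(c)\le w(E_c)\le w(E)$. So it misses $E$, and replacing $E_c$ with a parallel copy of $D_c$ gives a counterexample with fewer loops.
\end{proof}

We now turn to families. The spheres that are split off by surgery will not actually be removed. They remain attached through small balls, and we stop counting their weight. Let $K=[0,1]^n$.

\begin{dfn}
\label{d:Family}
A \textit{family} consists of diffeomorphisms $f_x$ of $M$, depending continuously on $x\in K$, and finitely many necks. We write $S_x=f_x(S)$. A \textit{neck} is a smooth ball in $M\setminus G$, with boundary transverse to $S_x$, which varies continuously with $x$ in the closure of an open set $O\subset K$. It is \textit{present} over $\overline O$ and \textit{active} over $O$.

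We say $x$ is \textit{pinched} if the boundary of some active neck meets $S_x$ in a loop that is essential in $S_x$. Otherwise all the loops on the boundaries of active necks bound disks in $S_x$. We call these disks \textit{discarded}, and the closure of their complement is the \textit{core} $A_x$. We require that
\begin{enumerate}
\item the necks present at $x$ are disjoint, and their union misses some $X_t$, and
\item if $x$ is not pinched then $A_x$ is transverse to $G$.
\end{enumerate}
The \textit{width} of the family is the largest weight of a core, or 0 if there is none. A \textit{refinement} is a family obtained by adding necks, and composing each $f_x$ with a diffeomorphism supported away from the old necks present at $x$.
\end{dfn}

The unpinched parameters form a compact set on which $w(A_x)$ is upper semicontinuous, so the width is finite. A core does not lie in a ball, so it lies outside the active necks.

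Necks are made as follows. Let $D$ be a disk with a thin product neighborhood $D\times[-1,1]$ that meets $G$ in $m$ vertical arcs, and suppose the annulus $\bdy D\times[-1,1]$ lies in the surface. To \textit{pinch along $D$} is to perform the following level preserving ambient isotopy near this product. For each point of $D\cap G$ in turn, push a thin finger of the annulus along an arc in $D$, almost to that point. Activate a small neck around the finger behind its tip, push the tip across $G$, and remove the neck. When this has been done $m$ times, the middle circle of the annulus bounds a subdisk of $D$ that misses $G$. Shrink this subdisk, and enclose it in a small neck which then stays active. Other sheets of the surface that cross $D$ are carried along. Apart from a discarded tip, the annulus is always transverse to $G$ and has weight at most $2m$. At the end each half of it has weight $m$.

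Next let $\Sigma$ be a union of disjoint spheres that miss the necks and are in general position with respect to $G$ and the surface. For each loop $c$ of intersection choose a disk of weight $m(c)$ that it bounds in $\Sigma$, breaking ties by avoiding a base point on each sphere. These disks are nested or disjoint. To \textit{pinch along $\Sigma$} is to pinch along them one at a time, innermost first, stopping after the first loop that is essential in the surface. After we pinch an inessential loop, one half of its annulus lies in a disk cut off by the new neck. We push $\Sigma$ off the neck toward that half before going on. In this way the interior of each disk we use meets the surface only in disks already cut off. Thus the core changes only along the annuli and by discarding disks, and condition (2) persists.

Each new neck can be confined to an arbitrarily small neighborhood of a point of $M\setminus G$. It then meets $X_t$ only for $t$ in a short interval, and the same is true for the levels of any product $\Sigma\times[0,1]$. If, for each $x$ in a compact set, some level misses all necks present, then so does an interval of levels of definite length. Hence, by choosing necks one at a time and small enough, we can preserve any finite number of conditions of this kind, including (1). We will always do so.

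Suppose now we have a family of width $W$. By condition (1) and Sard's theorem, each $x\in K$ has a number $t$ and a connected neighborhood throughout which the following hold. The necks active at $x$ remain active, and $X_t$ misses all necks present. Furthermore, if $x$ is not pinched, $X_t$ is transverse to the core determined by just the necks active at $x$.

Divide $K$ into a grid of small cubes. For a face $\sigma$ of the grid, of any dimension, let $\sigma^*$ be the union of the cubes containing it. We take the grid so fine that, for each vertex $v$, the set $v^*$ lies in one of these neighborhoods, with number $t(v)$. Let $X_\sigma$ be the union of the $X_{t(v)}$ over the vertices of $\sigma$. This is a skeleton, and it misses every neck present over $\sigma^*$.

Consider the necks that are active throughout $\sigma^*$. If one has an essential loop on its boundary, we call $\sigma$ \textit{pinched}. Otherwise, for each $x\in\sigma^*$, discarding the disks they cut off leaves a surface $A_\sigma\subset S_x$. It is transverse to $X_\sigma$, has weight at most $W$, and contains $A_x$ if $x$ is not pinched. By isotopy extension, the surface $A_\sigma$ near $X_\sigma$ is independent of $x\in\sigma^*$, up to diffeomorphisms of $M$ that preserve $X_\sigma$ and vary continuously with $x$. We fix such an identification. We may then speak of a single graph $\Theta_\sigma$, and anything constructed close enough to $X_\sigma$ is defined, and misses the necks, over all of $\sigma^*$.

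If $\tau\subset\sigma$ and $\sigma$ is not pinched, then neither is $\tau$, and over $\sigma^*\subset\tau^*$ we have $X_\tau\subset X_\sigma$ and $A_\sigma\subset A_\tau$. Since $\bdy A_\sigma$ misses $X_\sigma$, an arc of $\Theta_\tau$ whose ends are points of $\Theta_\sigma$ is an arc of $\Theta_\sigma$.

Let $V_\sigma\subset\sigma^*$ be the open star of the center of $\sigma$ in the barycentric subdivision of the grid. Two of these sets meet only when one face contains the other. Choose closed sets $K_\sigma\subset V_\sigma$ that still cover $K$.

Finally we fix some constants, which depend only on $M$ and $n$. Let $\epsilon_0=1$. Given $\epsilon_k$, let $b_k$ be the integer of Claim \ref{c:Markers} for $\eta=\epsilon_k/2$, and let
\[\epsilon_{k+1}=\frac{\epsilon_k}{8\cdot3^n(1+db_k)}.\]
Set $b=\max(b_0,\dots,b_n)$, $L=2b(n+1)^2+1$ and $N=(b+1)L$. We call a face $\sigma$ \textit{heavy} if it is not pinched and $w(A_\sigma)>W-L$.

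\begin{clm}
\label{c:Spheres}
There is a number $W_0$, depending only on $M$ and $n$, such that if $W\ge W_0$ we can make the following choices. Each heavy face $\tau$ has a number $\beta\le b$, a set $P_\tau$ of points of $\Theta_\tau$, $N$ disjoint markers $(H_j,Y_j)$ with neighborhoods $R_j$, and a union of spheres $\Sigma_\tau$, all missing the necks over $\tau^*$, such that
\begin{enumerate}
\item $\Theta_\tau[P_\tau]$ misses the $R_j$ and has no light component,
\item $\Sigma_\tau$ is as in the conclusion of Claim \ref{c:LeastWeight}, for $Z_\tau=\Theta_\tau[P_\tau]\cup\bigcup Y_j$, and
\item if $\sigma$ is a heavy face properly containing $\tau$, then the points of the $H_j$ lie in $P_\sigma$, and over $\sigma^*$ the spheres $\Sigma_\sigma$ miss $\Theta_\tau[P_\tau]$ and the $R_j$.
\end{enumerate}
\end{clm}

\begin{proof}
We proceed by downward induction on $k=\dim\tau$, arranging also that $P_\tau$ omits at most $\epsilon_kW$ points of $\Theta_\tau$. Let $U$ be the set of points of $\Theta_\tau$ that lie outside $P_\sigma$ for some heavy $\sigma$ properly containing $\tau$. There are at most $3^n$ such faces, and each $\Theta_\sigma$ contains all but at most $L$ points of $\Theta_\tau$. So for large $W$,
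\[|U|\le3^n(\epsilon_{k+1}W+L)\le\frac{\epsilon_kW}{4(1+db_k)}\le\frac{W}{4b_k}.\]
Claim \ref{c:Markers}, applied to $A_\tau$ with $\eta=\epsilon_k/2$, gives $\beta$, a set $P$, and at least $(W-L)/b_k$ markers. For large $W$ we may select $N$ of them that miss $U$. Obtain $P_\tau$ from $P$ by deleting $U$, the points of the selected $H_j$, and then all light components. The number of points omitted is at most
\[\epsilon_kW/2+(1+db_k)(|U|+Nb_k),\]
which is at most $\epsilon_kW$ for large $W$.

For $\sigma$ as in (3), the graphs $\Theta_\tau[P_\tau]$ and $H_j$ lie in $\Theta_\sigma[P_\sigma]$, and so miss $\Sigma_\sigma$. By compactness of $\sigma^*$ the same holds for sufficiently thin $R_j$. Now apply Claim \ref{c:LeastWeight} to the balls of the selected markers. Finally, push the resulting spheres out of a large ball in each cell, by an isotopy supported away from $X_\tau\cup Z_\tau$. This preserves (2), and brings the spheres close enough to $X_\tau$ to miss the necks.
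\end{proof}

\begin{clm}
\label{c:Width}
A family of width $W\ge W_0$ has a refinement of smaller width.
\end{clm}

\begin{proof}
Thicken each $\Sigma_\tau$ to a product $\Sigma_\tau\times[0,1]$, so thin that every level has the properties in Claim \ref{c:Spheres}. We modify the family in $n+1$ rounds, treating the heavy faces in order of decreasing dimension. The modification for $\tau$ takes place over $V_\tau$ and inside $\Sigma_\tau\times[0,1]$, so faces of the same dimension do not interfere. We keep all new necks so small that, for each heavy face $\tau$ not yet treated and each $x\in K_\tau$, some level of $\Sigma_\tau\times[0,1]$ misses the necks present at $x$.

To treat $\tau$, choose such a level for each $x\in K_\tau$, in general position with respect to the current surface $S_x$. Nearby levels serve equally well for nearby parameters. We can therefore cover $K_\tau$ by finitely many open sets $O_i\subset V_\tau$, with no point in more than $n+1$ of them, and give them distinct levels $\Sigma_i$, with the following property. Over $O_i$ a neighborhood of $\Sigma_i$ misses the necks, and the surface in this neighborhood is constant up to an isotopy preserving $G$ and $\Sigma_i$. Over $O_i$, pinch along $\Sigma_i$ for a time given by a bump function supported in $O_i$. These operations have disjoint supports in $M$. We choose the bump functions so that, at each point of $K_\tau$, at least one of them runs to completion. After all the rounds we have a refinement.

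Let $x$ be a parameter that is not pinched at the end. We follow the weight of its core. Consider a round in which $x\in V_\sigma$ for one of the faces $\sigma$ being treated, and let $\beta$ and $(H_j,Y_j)$ be the data for $\sigma$. Take the core at the start of the round, and cap off its boundary with disjoint disks inside the necks, to get a closed surface $F$. The loops of $F$ that are completely pinched in this round bound disks in $F$. Let $\mathcal E$ be the set of maximal such disks. For each $E\in\mathcal E$ the core loses $w(E)$ points and gains $m(\bdy E)$. The other completely pinched loops lie in discarded disks, and contribute nothing. At most $n+1$ loops are partly pinched, and each adds at most $2b$. So the weight increases by at most
\begin{equation}
\label{e:Round}
2b(n+1)-\sum_{E\in\mathcal E}\bigl(w(E)-m(\bdy E)\bigr).
\end{equation}

Let $\kappa(E)$ be the number of points of $P_\sigma$ in $E$, plus the number of $Y_j$ in $E$. We assert that
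\begin{equation}
\label{e:Gain}
w(E)-m(\bdy E)\ge\frac{\kappa(E)}{b+1}.
\end{equation}
By Claim \ref{c:Spheres}(3), the earlier rounds did not disturb the surface near $Z_\sigma$ or the $R_j$, and these sets miss all necks. So each component of $Z_\sigma$, and each $R_j$, either lies in $F$ or is disjoint from $F$. Since $Z_\sigma$ also misses $\bdy E$, each of its components lies in $E$ or is disjoint from $E$. If $\kappa(E)=0$ then $E$ misses $Z_\sigma$, and \eqref{e:Gain} is Claim \ref{c:LeastWeight}. Otherwise $E$ contains some $Y_j$, or a connected subgraph that is not light. In either case $w(E)\ge\beta+1$. As $m(\bdy E)\le\beta$, the left side of \eqref{e:Gain} is at least $w(E)/(\beta+1)$. Moreover $w(E)\ge\kappa(E)$, because $E$ contains a point of $H_j$ whenever it contains $Y_j$. This proves \eqref{e:Gain}.

Now choose $\tau$ with $x\in K_\tau$. This face is not pinched. If it is not heavy, then the core began with weight at most $W-L$. By \eqref{e:Round} and \eqref{e:Gain} it ends with weight at most $W-L+2b(n+1)^2=W-1$.

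Suppose $\tau$ is heavy, and consider one of its $N$ markers. There are three possibilities. First, $R_j$ may lie outside the original core. It then contributes at least 1 to the amount by which the original weight falls short of $w(A_\tau)\le W$. Second, $R_j$ may leave the core during the treatment of a larger face $\sigma$. Since it misses $\Sigma_\sigma\times[0,1]$, it lies in a disk $E\in\mathcal E$ of that round. Its points are in $P_\sigma$, so it contributes at least 1 to $\kappa(E)$. Third, $R_j$ may still be in the core when $\tau$ is treated. At $x$ the pinching along some level $\Sigma_i$ runs to completion, and meets no essential loop. The complement in $F$ of the disks of $\mathcal E$ is therefore disjoint from $\Sigma_i$. It is connected and does not lie in a ball, so it misses the balls bounded by $\Sigma_i$. One of these balls contains $Y_j$. Thus $Y_j$ lies in some $E\in\mathcal E$, and again contributes 1 to $\kappa(E)$.

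The markers are disjoint, so these contributions add. The final weight is at most
\[W+2b(n+1)^2-\frac{N}{b+1}=W-1.\qedhere\]
\end{proof}

\begin{clm}
\label{c:Contract}
If $g>dW_0/4$ then every map $\phi:\bdy K\to\Gamma(S)$ is null-homotopic.
\end{clm}

\begin{proof}
The image of $\phi$ lies in a finite subcomplex, with $r$ vertices, say. Represent each of its vertices $v$ by a disk $D_v$, so that adjacent vertices have disjoint disks. (One may use least area disks with geodesic boundaries \cite{MY81}, separating two boundaries slightly if they coincide.) Put $S$ and these disks in general position with respect to $G$. Parameterize the pinch along each $D_v$ so that it is complete at time 1, and stationary afterward. Let $\phi_v$ be the barycentric coordinate of $\phi$ at $v$. If $x\in K$ lies a fraction $\rho$ of the way from the center to $x'\in\bdy K$, pinch $S$ along each $D_v$ for time $2r\rho\,\phi_v(x')$. The disks in use at any one parameter are disjoint, so this defines a family.

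Let $O_v$ be the set where the final neck for $D_v$ is active. These sets cover $\bdy K$, and $\phi_v>0$ on $O_v\cap\bdy K$. By repeated use of Claim \ref{c:Width}, pass to a refinement of width less than $W_0$. Choose a grid for this family as before.

For each face $\sigma$ that is not pinched, choose a regular neighborhood $Q_\sigma$ of $X_\sigma$ which, over $\sigma^*$, misses the necks and meets $A_\sigma$ in a regular neighborhood of $A_\sigma\cap X_\sigma$. By working in order of decreasing dimension, we arrange that $Q_\tau\subset\operatorname{int}Q_\sigma$ over $\sigma^*$ whenever $\tau$ is a proper face of $\sigma$. The exterior of $Q_\sigma$ is a union of balls.

Some loop of $A_\sigma\cap\bdy Q_\sigma$ must be essential in $S_x$. If not, removing the disks that these loops bound would leave a connected surface of genus $g$ in $A_\sigma$. It cannot lie in a ball, so it would lie in $Q_\sigma$. But $\Theta_\sigma$ has at most $dW_0/2$ arcs, so each component of $A_\sigma\cap Q_\sigma$ has genus at most $dW_0/4<g$. Any other intersections of $\bdy Q_\sigma$ with $S_x$ lie in discarded disks, and after a perturbation they are inessential loops. Hence some loop of $A_\sigma\cap\bdy Q_\sigma$ bounds a compressing disk for $S_x$. Pulling this disk back by $f_x$ gives a vertex of $\Gamma(S)$, which we may take to be constant over $\sigma^*$. Label $V_\sigma$ with this vertex.

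In the same way, for each neck and each component of its active set over which its boundary has an essential loop, label that component with a compressing disk bounded by one such loop. We use the label $v$ for $O_v$. The labeled open sets cover $K$. The labels of the sets containing a given $x$ come from disjoint spheres, so they have disjoint boundaries and span a simplex. A partition of unity subordinate to this cover therefore defines a map $\psi:K\to\Gamma(S)$. As the $O_v$ cover $\bdy K$, we may assume that only they contribute there. Then for $x\in\bdy K$, the point $\psi(x)$ lies in the smallest simplex containing $\phi(x)$. So $\phi$ is homotopic to the restriction of $\psi$, and is null-homotopic.
\end{proof}

The number $W_0$ does not depend on $S$. Applying Claim \ref{c:Contract} in each dimension up to $n$ thus gives the number $g_n$, and a Heegaard surface of index $n$ has genus at most $g_n$. By \cite[Theorem 1.1]{Li07}, a closed, orientable, irreducible, atoroidal 3-manifold has only finitely many Heegaard surfaces of each genus, up to isotopy. This completes the proof of Theorem \ref{t:Finiteness}.

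For Theorem \ref{t:Seifert} we need a supply of topologically minimal surfaces. It comes from Smith's theorem \cite[Chapter III]{Bre72}: if a group of prime order $p$ acts simplicially on a contractible, finite dimensional complex, then the fixed set has the mod $p$ homology of a point.

\begin{clm}
\label{c:Smith}
Let $S'$ be a strongly irreducible Heegaard surface of genus at least two. Its lift $S$ to a cyclic cover of prime degree is topologically minimal.
\end{clm}

\begin{proof}
Lift a hyperbolic metric from $S'$ to $S$. The deck group acts on $\Gamma(S)$, and a fixed point lies in the interior of an invariant simplex. The geodesic boundaries of the disks of this simplex form an invariant 1-manifold, so they project to simple loops in $S'$ which are disjoint or equal. Each of these loops has a power that is trivial in the handlebody on the side of its disk. Free groups are torsion free, so by Dehn's lemma the loop bounds a disk on that side. By strong irreducibility, all the disks of the simplex lie on one side of $S$.

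Thus the fixed set lies in the two disjoint subcomplexes spanned by the disks on either side. It meets both, since the preimage of a compressing disk for $S'$ gives an invariant simplex. So the fixed set is disconnected, and $\Gamma(S)$ is not contractible.
\end{proof}

Now let $M$ be as in Theorem \ref{t:Seifert}. Such a manifold is irreducible and non-Haken \cite[Chapter VI]{Jac80}. Its Heegaard genus is two, since it has a vertical splitting of that genus and its fundamental group is not cyclic. Its fibers are the orbits of a circle action. If $p$ is a prime that does not divide the multiplicity of any exceptional fiber, then the subgroup of order $p$ acts freely, and the quotient is a Seifert fibered space of the same kind. A genus two Heegaard surface of the quotient is strongly irreducible by \cite{CG87}. By Claim \ref{c:Smith}, it lifts to a topologically minimal Heegaard surface of genus $p+1$ in $M$. By Theorem \ref{t:Finiteness} the index of this surface tends to infinity with $p$, which proves Theorem \ref{t:Seifert}.

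\begin{thebibliography}{CKM17}

\bibitem[Bac10]{Bac10}
D.~Bachman, \emph{Topological index theory for surfaces in 3-manifolds}, Geom. Topol. \textbf{14} (2010), 585--609.

\bibitem[BJ10]{BJ10}
D.~Bachman and J.~Johnson, \emph{On the existence of high index topologically minimal surfaces}, Math. Res. Lett. \textbf{17} (2010); arXiv:0909.2693.

\bibitem[Bre72]{Bre72}
G.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[CG87]{CG87}
A.~Casson and C.~Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. \textbf{27} (1987), 275--283.

\bibitem[CG18]{CG18}
T.~Colding and D.~Gabai, \emph{Effective finiteness of irreducible Heegaard splittings of non-Haken 3-manifolds}, Duke Math. J. \textbf{167} (2018); arXiv:1411.2509.

\bibitem[CKM17]{CKM17}
O.~Chodosh, D.~Ketover and D.~Maximo, \emph{Minimal hypersurfaces with bounded index}, Invent. Math. \textbf{209} (2017), 617--664.

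\bibitem[CR18]{CR18}
M.~Campisi and M.~Rathbun, \emph{Hyperbolic manifolds containing high topological index surfaces}, Pacific J. Math. \textbf{296} (2018); arXiv:1706.00462.

\bibitem[CT20]{CT20}
M.~Campisi and L.~Torres, \emph{The disk complex and topologically minimal surfaces in the 3-sphere}, J. Knot Theory Ramifications \textbf{29} (2020); arXiv:1912.03329.

\bibitem[FO84]{FO84}
W.~Floyd and U.~Oertel, \emph{Incompressible surfaces via branched surfaces}, Topology \textbf{23} (1984), 117--125.

\bibitem[GO89]{GO89}
D.~Gabai and U.~Oertel, \emph{Essential laminations in 3-manifolds}, Ann. of Math. \textbf{130} (1989), 41--73.

\bibitem[Hat76]{Hat76}
A.~Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds}, Topology \textbf{15} (1976), 343--347.

\bibitem[Jac80]{Jac80}
W.~Jaco, \emph{Lectures on three-manifold topology}, CBMS Regional Conference Series in Mathematics 43, Amer. Math. Soc., 1980.

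\bibitem[Lee15]{Lee15}
J.~H. Lee, \emph{On topologically minimal surfaces of high genus}, Proc. Amer. Math. Soc. \textbf{143} (2015); arXiv:1301.4752.

\bibitem[Li06]{Li06}
T.~Li, \emph{Heegaard surfaces and measured laminations, II: non-Haken 3-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006), 625--657.

\bibitem[Li07]{Li07}
T.~Li, \emph{Heegaard surfaces and measured laminations, I: the Waldhausen conjecture}, Invent. Math. \textbf{167} (2007), 135--177.

\bibitem[MS88]{MS88}
J.~Morgan and P.~Shalen, \emph{Degenerations of hyperbolic structures, II: measured laminations in 3-manifolds}, Ann. of Math. \textbf{127} (1988), 403--456.

\bibitem[MY81]{MY81}
W.~Meeks and S.-T. Yau, \emph{The equivariant Dehn's lemma and loop theorem}, Comment. Math. Helv. \textbf{56} (1981), 225--239.

\bibitem[Pit81]{Pit81}
J.~Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Mathematical Notes 27, Princeton Univ. Press, 1981.

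\end{thebibliography}

\end{document}
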